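\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\fo{\mathfrak{o}}
\def\fp{\mathfrak{p}}
\def\G{\Gamma}
\def\bs{\backslash}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\SL{\mathrm{SL}}
\def\PSL{\mathrm{PSL}}
\def\Hom{\mathrm{Hom}}
\def\Ind{\mathrm{Ind}}
\def\New{\mathrm{New}}
\def\Res{\mathrm{Res}}
\def\ord{\mathrm{ord}}

\begin{document}

\title[Non-vanishing of $\cL$-invariants]{Non-vanishing theorems for $p$-adic $\cL$-invariants of modular forms: the weight and level aspects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
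This paper concerns the conjecture that the $\cL$-invariant of a newform which is special at $p$ never vanishes. For every prime $p$ and every tame level, we prove it for all newforms of even weight $k\ge4$ and trivial character, apart from a number of exceptions which is bounded independently of $k$. The bound is explicit and linear in the index of the level, so the proportion of exceptions is $O(1/k)$ with an absolute constant. Applications to the level aspect and to exceptional zeros of $p$-adic $L$-functions are given. We also treat Mumford curves, and Hilbert modular forms at primes of degree one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime and $f$ a newform of even weight $k$ and trivial character whose level is exactly divisible by $p$. Mazur, Tate and Teitelbaum \cite{MTT} found that the $p$-adic $L$-function of $f$ can vanish at the center although the complex $L$-function does not. They predicted that its derivative is then the complex central value times a local factor $\cL(f)$. This was proved by Greenberg and Stevens \cite{GS} for $k=2$, and by Kato--Kurihara--Tsuji and Stevens \cite{St} in general. See also \cite{Or,Em05}, and see \cite{BDI,Co05} for the agreement of the various definitions of $\cL(f)$. The formula determines the order of the zero only if
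\begin{equation}\label{conj}
\cL(f)\neq0 .
\end{equation}
It is conjectured that \eqref{conj} always holds (cf. \cite{MTT,Gr}).

For elliptic curves over $\Q$, \eqref{conj} follows from the transcendence theorem of Barr\'e-Sirieix, Diaz, Gramain and Philibert \cite{BDGP}. No analogue of that theorem is known for $k>2$. One can check \eqref{conj} for a given form by computation \cite{ABGT,BP}, and in small weight it can sometimes be read off from the residual Galois representation \cite{BM}. The work closest to ours is due to An \cite{An}. Fix an irreducible residual representation whose restriction to a decomposition group at $p$ is reducible and sufficiently generic. Using ghost series, An determines the valuations of the $\cL$-invariants of the corresponding newforms of weight $k$, with $O(\log k)$ exceptions. There is also a related result of Calegari and Sardari \cite{CS} on the vanishing of $a_p$ (cf. Remark \ref{compare}).

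In this paper we prove \eqref{conj} with $O(1)$ exceptions in each weight $k\ge4$. No condition is imposed on $p$ or on the residual representations. We do not show that the exceptional set is empty, so the full conjecture remains open. Some notation is needed for the precise statements.

Fix an embedding $\overline{\Q}\to\overline{\Q}_p$. Throughout, $k\ge4$ is even and $N$ is a positive integer prime to $p$. Put $\psi(N)=[\SL_2(\Z):\G_0(N)]$. We write $\nu(N)$ for the number of prime divisors of $N$ and $\sigma_0(N)$ for the number of its divisors. Let $\New_k(pN)$ be the set of normalized newforms in $S_k(\G_0(pN))$. The $p$-new subspace of $S_k(\G_0(pN))$ has dimension
\[
D_k(N)=\sum_{N'|N}\sigma_0(N/N')\,|\New_k(pN')|.
\]
For $\lambda\in\overline{\Q}_p$, the multiplicity of $\lambda$ as an $\cL$-invariant on this subspace is
\[
m_k(N,\lambda)=\sum_{N'|N}\sigma_0(N/N')\,|\{f\in\New_k(pN')\mid \cL(f)=\lambda\}|.
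\]
Finally, set
\[
\kappa_2=12,\qquad \kappa_3=8,\qquad \kappa_p=2p\quad(p\ge5).
\]
The main theorem reads as follows.

\begin{thm}\label{main}
For every prime $p$, every $N$ prime to $p$, every even $k\ge4$ and every $\lambda\in\overline{\Q}_p$,
\[
m_k(N,\lambda)\le\kappa_p\Big(\frac{\psi(N)}{12}+2^{\nu(N)+1}\Big).
\]
\end{thm}

The right-hand side does not involve $k$. Comparing it with the dimension formula, we obtain the following density statements.

\begin{thm}\label{density}
Keep the notation as above.
\begin{enumerate}
\item (weight aspect) Fix $p$ and $N$. Then \eqref{conj} holds for all but $O_{p,N}(1)$ forms in $\New_k(pN)$. In particular, it holds for a proportion tending to $1$ as $k\to\infty$.
\item (level aspect) Fix $p$ and $k$. Then
\[
\limsup_{N\to\infty,\ p\nmid N}\ \frac{m_k(N,0)}{D_k(N)}\le\frac{\kappa_p}{(p-1)(k-1)}.
\]
If $p\ge5$, the right-hand side is at most $5/(2k-2)$, which is less than $1$ for every $k\ge4$.
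\item (uniform bound) For all $p,N,k$ and $\lambda$, we have $m_k(N,\lambda)\le 600\,D_k(N)/k$.
\end{enumerate}
\end{thm}

For $p$-adic $L$-functions this has the following consequence.

\begin{cor}\label{zero}
All but at most $\kappa_p(\psi(N)/12+2^{\nu(N)+1})$ forms $f\in\New_k(pN)$ have the following property. Let $\chi$ be a trivial or quadratic Dirichlet character of conductor prime to $pN$ such that $a_p(f)=\chi(p)p^{k/2-1}$ and $L(f,\chi,k/2)\ne0$. Then the exceptional zero of $L_p(f,\chi,s)$ at $s=k/2$ is simple.
\end{cor}

Next we turn to cocompact groups, which need not be arithmetic. Put $G=\PGL_2(\Q_p)$ and $K=\PGL_2(\Z_p)$. Let $\G\subset G$ be a discrete cocompact subgroup. Let $W$ be a finite dimensional representation of $\G$, over a finite extension of $\Q_p$, which has a stable lattice. We denote by $S_k(\G,W)$ the space of $W$-valued rigid analytic modular forms of weight $k$ for $\G$. Let $S_k(\G,W)_\lambda$ be the subspace on which Coleman's period map is $\lambda$ times Schneider's (see Section \ref{pre}). Thus it consists of the forms whose $\cL$-invariant in the sense of Teitelbaum \cite{Te} is $\lambda$.

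\begin{thm}\label{mumford}
For every even $k\ge4$ and every $\lambda$,
\[
\dim S_k(\G,W)_\lambda\le\kappa_p\,|\G\bs G/K|\,\dim W .
\]
If $\G$ is torsion free, then $\dim S_k(\G,W)_\lambda\le\frac{24}{k-1}\dim S_k(\G,W)$.
\end{thm}

This applies to Hilbert modular forms at a prime of degree one (Corollary \ref{hilbert}).

We now describe the method and how it differs from the earlier ones. The results of \cite{BM,An} give non-vanishing by locating $\cL(f)$ $p$-adically. We do not locate any $\cL$-invariant, but bound the number of times that a given value can occur. There are three steps:
\begin{itemize}
\item Following Breuil \cite{Br04,Br10}, a form with $\cL$-invariant $-\lambda$ gives an equivariant map with values in a space $\cO_\lambda$ of functions with logarithmic singularities.
\item Such a map takes its values in the dual of a Banach representation $B(k,\lambda)$. By theorems of Colmez \cite{Co10} and Colmez--Dospinescu--Pa\v{s}k\=unas \cite{CDP}, the reduction of $B(k,\lambda)$ has length at most $4$, however large $k$ is.
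\item Each constituent of the reduction is generated by a representation of $K$ of dimension at most $p$. After reduction, the maps are therefore counted by modular symbols of level $N$ with coefficients of bounded dimension.
\end{itemize}
The deep input is the local theory in the second step. Our contribution is to use it for the non-vanishing problem, with a count which is uniform in the level.

The plan of the paper is the following. Section 2 fixes notation and recalls the local results. In Section 3, we prove the key estimate (Theorem \ref{key}). Sections 4 to 6 contain the proofs of the results above. In the Appendix, we bound the number of generators of a module of divisors, which is needed for the constant in Theorem \ref{main}.

\section{Preliminaries}\label{pre}

Let $E\subset\overline{\Q}_p$ be a finite extension of $\Q_p$ with ring of integers $\fo$, uniformizer $\varpi$ and residue field $\F$. We assume that $E$ contains $\lambda$ and the unramified quadratic extension of $\Q_p$. The constructions below commute with finite extension of $E$, and we enlarge $E$ when necessary. Define a character of $G$, trivial on $K$, by
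\[
\eta(g)=(-1)^{\ord_p\det g}.
\]
Let $\log_\lambda=\log_0+\lambda\,\ord_p$ be the branch of the $p$-adic logarithm with $\log_\lambda(p)=\lambda$.

Let $\Omega=\PP^1(\C_p)\setminus\PP^1(\Q_p)$, with its standard covering by affinoids $\Omega_1\subset\Omega_2\subset\cdots$. We write $\cO$ for the space of rigid analytic functions on $\Omega$ defined over $E$, and $V\subset E[z]$ for the space of polynomials of degree at most $k-2$. Following \cite[\S3]{Br04}, let $\cO_\lambda$ be the space of functions on $\Omega$ whose restriction to each $\Omega_n$ is a finite sum
\[
F_n(z)+\sum_iP_i(z)\log_\lambda(z-z_i)\qquad(P_i\in V,\ z_i\in\Q_p),
\]
with $F_n$ rigid analytic on $\Omega_n$ and defined over $E$. For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, put
\[
(gF)(z)=\det(g)^{w/2}(bz+d)^{-w}F\Big(\frac{az+c}{bz+d}\Big),
\]
where $w=k$ on $\cO$, and $w=2-k$ on $V$ and $\cO_\lambda$. By loc.~cit., $\cO_\lambda$ is a Fr\'echet space with a continuous action of $G$, and the $(k-1)$-st derivative gives an exact sequence of $G$-modules
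\begin{equation}\label{seq}
0\longrightarrow V\longrightarrow\cO_\lambda\longrightarrow\cO\longrightarrow0 .
\end{equation}
(Our action differs from Breuil's by a unitary twist, chosen so that the center acts trivially.)

Let $\G$ be a subgroup of $G$ and $M$ an $\fo[\G]$-module. We write $\Hom_\G$ for $\fo[\G]$-linear maps. Since \eqref{seq} splits over $E$, it gives an exact sequence
\begin{equation}\label{long}
\Hom_\G(M,\cO_\lambda)\longrightarrow\Hom_\G(M,\cO)\stackrel{\delta_\lambda}{\longrightarrow}H^1(\G,\Hom_\fo(M,V)).
\end{equation}
To compute $\delta_\lambda$, fix a point $\tau\in\Omega$ in the unramified quadratic extension of $\Q_p$ and use the splitting
\[
F\longmapsto\frac1{(k-2)!}\int_\tau^z(z-t)^{k-2}F(t)\,dt,
\]
where the integral is Coleman's for the branch $\log_\lambda$. Then $\delta_\lambda$ is given by the cocycle of Coleman periods. Since $\log_\lambda$ is affine in $\lambda$, we have
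\[
\delta_\lambda=\delta_0+\lambda\,\delta_\ord .
\]
Here $\delta_0$ is Coleman's period map and $\delta_\ord$ is Schneider's (cf. \cite{Te}). We say that $\Phi\in\Hom_\G(M,\cO)$ has $\cL$-invariant $\lambda$ if $\delta_0\Phi=\lambda\,\delta_\ord\Phi$. The signs in this definition vary in the literature, but this is harmless because our bounds hold for every $\lambda$. From \eqref{long} we get Breuil's reformulation:

\begin{lem}\label{lift}
An element of $\Hom_\G(M,\cO)$ has $\cL$-invariant $\lambda$ if and only if it lifts to $\Hom_\G(M,\cO_{-\lambda})$.
\end{lem}

A vector in $\cO_\lambda$ is called $G$-bounded if its $G$-orbit is bounded. We now state the local results which we use.

\begin{thm}[Breuil, Colmez]\label{banach}
Let $k\ge4$ be even and $\lambda\in E$. There is an absolutely irreducible admissible unitary $E$-Banach representation $B(k,\lambda)$ of $G$ whose continuous dual is isomorphic, as an $E[G]$-module, to the space of $G$-bounded vectors in $\cO_\lambda$.
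\end{thm}

The representation $B(k,\lambda)$ is the universal unitary completion of the locally analytic representation dual to $\cO_\lambda$; see \cite[\S4]{Br04} and \cite[\S3]{Br10}. Its admissibility and irreducibility are proved in \cite{Co10}. See also \cite[\S5.1]{Em06}.

Let $\omega:\Q_p^\times\to\F_p^\times$ be the reduction of $x\mapsto x|x|_p$. For smooth characters $\chi_1,\chi_2:\Q_p^\times\to\F^\times$, let $\Ind(\chi_1\otimes\chi_2)$ be the smooth induction from the upper Borel subgroup of $\GL_2(\Q_p)$.

\begin{thm}[{\cite[Theorem 1.4]{CDP}}]\label{reduction}
Let $p$ be any prime. Let $B$ be an absolutely irreducible admissible unitary $E$-Banach representation of $\GL_2(\Q_p)$, and $\Theta\subset B$ an open bounded stable lattice. Then $\Theta/\varpi\Theta$ has finite length. After enlarging $E$, its semisimplification is either absolutely irreducible, or contained in the semisimplification of
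\[
\Ind(\chi_1\otimes\chi_2\omega^{-1})\oplus\Ind(\chi_2\otimes\chi_1\omega^{-1})
\]
for some $\chi_1,\chi_2$.
\end{thm}

By Barthel and Livn\'e \cite{BL}, $\Ind(\chi_1\otimes\chi_2)$ is absolutely irreducible if $\chi_1\ne\chi_2$. If $\chi_1=\chi_2=\chi$, it has two constituents, namely $\chi\circ\det$ and the twist of the Steinberg representation by $\chi$. Distinct ordered pairs $(\chi_1,\chi_2)$ have no constituent in common. In particular,
\begin{equation}\label{twist}
\pi\otimes\eta\not\simeq\pi\quad\text{if $p$ is odd and $\pi$ is a constituent of a principal series.}
\end{equation}

\section{A multiplicity bound independent of the weight}

The following finiteness condition covers both modular symbols and cocompact groups.

\begin{Def}\label{finite}
Let $\G$ be a subgroup of $G$, not necessarily discrete, and $M$ an $\fo[\G]$-module. We call $(\G,M)$ a finite pair if $G=\coprod_{i=1}^h\G g_iK$ with $h<\infty$, and if $M$ is finitely generated over $\fo[\G_i]$ for each $i$, where $\G_i=\G\cap g_iKg_i^{-1}$. Let $d_i$ be the least number of generators of $M$ over $\fo[\G_i]$, and put
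\[
\mu(\G,M)=d_1+\cdots+d_h .
\]
\end{Def}

In this section we fix a finite pair $(\G,M)$ and write $\mu=\mu(\G,M)$. We also fix generators $m_{ij}$ $(1\le j\le d_i)$ of $M$ over $\fo[\G_i]$. Note that $(\G,M\otimes\eta)$ is again a finite pair.

\begin{lem}\label{bounded}
If $\varphi\in\Hom_\G(M,\cO_\lambda)$, then every vector in $\varphi(M)$ is $G$-bounded.
\end{lem}

\begin{proof}
The set $C=\bigcup_{i,j}Kg_i^{-1}\varphi(m_{ij})$ is compact. The topology of $\cO_\lambda$ is defined by non-archimedean seminorms, so the $\fo$-span of $C$ is bounded.

Let $m\in M$ and $g\in G$. Write $g=ug_i^{-1}\gamma$ with $u\in K$ and $\gamma\in\G$, so that $g\varphi(m)=ug_i^{-1}\varphi(\gamma m)$. The element $\gamma m$ is an $\fo$-linear combination of elements $\gamma'm_{ij}$ with $\gamma'\in\G_i$, and
\[
ug_i^{-1}\varphi(\gamma'm_{ij})=u\,(g_i^{-1}\gamma'g_i)\,g_i^{-1}\varphi(m_{ij})\in C .
\]
Hence the orbit of $\varphi(m)$ lies in the $\fo$-span of $C$.
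\end{proof}

For a smooth representation $\pi$ of $G$ over $\F$, let $\pi^\vee=\Hom_\F(\pi,\F)$ be the full linear dual, and set
\[
n(\pi)=\dim_\F\Hom_\G(M,\pi^\vee).
\]
By left exactness, $n(\pi)\le n(\pi')+n(\pi/\pi')$ for every subrepresentation $\pi'$ of $\pi$.

\begin{lem}\label{modp}
Let $\Theta$ be an open bounded $G$-stable lattice in $B(k,\lambda)$. Then
\[
\dim_E\Hom_\G(M,\cO_\lambda)\le n(\Theta/\varpi\Theta).
\]
\end{lem}

\begin{proof}
Put $\Theta'=\Hom_\fo(\Theta,\fo)$. This is a $G$-stable lattice in the continuous dual of $B(k,\lambda)$, which we regard as a subspace of $\cO_\lambda$ by Theorem \ref{banach}. Let $H=\Hom_\G(M,\Theta')$. By Lemma \ref{bounded}, any $\varphi\in\Hom_\G(M,\cO_\lambda)$ takes its values in $\Theta'[1/p]$. Since $M$ is finitely generated over $\fo[\G]$, a non-zero multiple of $\varphi$ lies in $H$. Therefore $H[1/p]=\Hom_\G(M,\cO_\lambda)$.

The natural map $\Theta'/\varpi\Theta'\to(\Theta/\varpi\Theta)^\vee$ is injective and $\Theta'$ is torsion free. Hence we have an injection
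\[
H/\varpi H\hookrightarrow\Hom_\G(M,(\Theta/\varpi\Theta)^\vee).
\]
Let $U\subset H[1/p]$ be a finite dimensional subspace. Since $\bigcap_r\varpi^rH=0$, the $\fo$-module $U\cap H$ contains no $E$-line. It spans $U$ and $\fo$ is complete, so it is free of rank $\dim U$. It is also saturated in $H$, so its reduction injects into $H/\varpi H$. Thus $\dim U\le n(\Theta/\varpi\Theta)$.
\end{proof}

\begin{lem}\label{generate}
Suppose that $\pi$ is generated under $G$ by a finite dimensional $K$-stable subspace $\sigma$. Then $n(\pi)\le\mu\dim\sigma$.
\end{lem}

\begin{proof}
The subspace $g_i\sigma$ is stable under $\G_i$. Restriction of linear forms gives a map
\[
\Hom_\G(M,\pi^\vee)\longrightarrow\bigoplus_{i=1}^h\Hom_{\G_i}(M,(g_i\sigma)^\vee).
\]
Suppose that $\varphi$ is in the kernel. For $m\in M$, $\gamma\in\G$ and $v\in\sigma$, we have
\[
\varphi(m)(\gamma g_iv)=\varphi(\gamma^{-1}m)(g_iv)=0 .
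\]
The vectors $\gamma g_iv$ span $\pi$, so $\varphi=0$. Hence the map is injective. Its $i$-th summand has dimension at most $d_i\dim\sigma$, and the claim follows.
\end{proof}

For an irreducible $\pi$, let $s(\pi)$ be the least dimension of a non-zero $K$-stable subspace of $\pi$.

\begin{lem}\label{weights}
Let $\pi$ be an irreducible smooth representation of $G$ over $\F$.
\begin{enumerate}
\item We have $s(\pi)\le p$. If $\pi$ is an irreducible principal series, then $s(\pi)\le p-1$.
\item We have $n(\pi)+n(\pi\otimes\eta)\le2\mu\,s(\pi)$. If $\pi\otimes\eta\not\simeq\pi$, then $n(\pi)+n(\pi\otimes\eta)\le\mu\,s(\pi)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $K(1)$ be the kernel of $K\to\PGL_2(\F_p)$. It is a normal pro-$p$ subgroup, so it acts trivially on any irreducible $K$-subrepresentation of $\pi$. The irreducible representations of $\GL_2(\F_p)$ over $\F$ are the twists of $\mathrm{Sym}^j\F^2$ with $0\le j\le p-1$. This gives $s(\pi)\le p$.

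If $\pi$ is a principal series, then $\pi^{K(1)}$ has dimension $p+1$. Take an irreducible subrepresentation of $\pi^{K(1)}$. If its dimension is $p$, it is a twist of the Steinberg module of the finite group, which is injective. It then has a complement of dimension $1$. In either case $s(\pi)\le p-1$.

(2) Let $\sigma\subset\pi$ be $K$-stable of dimension $s(\pi)$. It generates both $\pi$ and $\pi\otimes\eta$, so the first claim follows from Lemma \ref{generate}. Since $\eta$ is trivial on $K$, the diagonal copy of $\sigma$ in $\pi\oplus(\pi\otimes\eta)$ is $K$-stable. The subrepresentation which it generates surjects onto each summand. If the summands are not isomorphic, it is therefore the whole direct sum, and we apply Lemma \ref{generate} to this sum.
\end{proof}

\begin{thm}\label{key}
Let $(\G,M)$ be a finite pair. For every even $k\ge4$ and every $\lambda$,
\[
\dim_E\Hom_\G(M,\cO_\lambda)+\dim_E\Hom_\G(M\otimes\eta,\cO_\lambda)\le\kappa_p\,\mu(\G,M).
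\]
\end{thm}

\begin{proof}
We enlarge $E$ so that the conclusion of Theorem \ref{reduction} holds for $B(k,\lambda)$. Apply Lemma \ref{modp} to $M$ and to $M\otimes\eta$. The left-hand side is then at most
\begin{equation}\label{sum}
\sum_\pi\big(n(\pi)+n(\pi\otimes\eta)\big),
\end{equation}
where $\pi$ runs over the constituents of $\Theta/\varpi\Theta$, counted with multiplicity. We estimate this sum by Lemma \ref{weights}.

\smallskip
\noindent
(Case I) The reduction is irreducible. Then \eqref{sum} is at most $2p\mu\le\kappa_p\mu$.

\smallskip
In the remaining cases, the constituents occur among those of the two principal series in Theorem \ref{reduction}. The sum of $s(\pi)$ over the constituents coming from one principal series is at most $p-1$ if that series is irreducible, and at most $1+p$ if it is reducible.

\smallskip
\noindent
(Case II) The reduction is reducible and $p\ge5$. If both principal series were reducible, we would have $\chi_1=\chi_2\omega^{-1}$ and $\chi_2=\chi_1\omega^{-1}$. This gives $\omega^2=1$, which is false. Hence $\sum_\pi s(\pi)\le2p$. By \eqref{twist}, the sum \eqref{sum} is at most $2p\mu$.

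\smallskip
\noindent
(Case III) The reduction is reducible and $p\le3$. Here $\sum_\pi s(\pi)\le2(p+1)$. For $p=3$, \eqref{twist} applies and we get $8\mu$. For $p=2$, the first bound in Lemma \ref{weights}-(2) gives $12\mu$.
\end{proof}

\begin{remark}\label{compare}
Bounding a multiplicity in characteristic zero by one in characteristic $p$ is a standard device, familiar from Hida theory. There is also a Galois-theoretic counterpart of Theorem \ref{key}. Allen and Calegari \cite{AC} proved, under Taylor--Wiles hypotheses, that global deformation rings are finite over local ones, and Calegari and Sardari \cite{CS} used finiteness of this kind to study eigenforms with $a_p=0$. Pan \cite{Pan} and Pa\v{s}k\=unas--Tung \cite{PT} proved finiteness theorems for big Hecke algebras by means of the $p$-adic Langlands correspondence. The triple $(k,a_p(f),\cL(f))$ determines the local Galois representation, so those theorems offer another route to Theorem \ref{density}-(1) in the cases which they cover. We have not seen this consequence recorded. Finiteness alone does not control the dependence on $p$ and $N$, which is needed for Theorem \ref{density}-(2),(3), and it does not apply to non-arithmetic groups.
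\end{remark}

\section{$\cL$-invariants of newforms; proof of Theorem \ref{main}}

Let $\G_N$ be the image in $G$ of the group
\[
\Big\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\GL_2(\Z[1/p])\ \Big|\ c\in N\Z[1/p],\ ad-bc\in p^{\Z}\Big\}.
\]
Let $\Delta$ be the module of divisors of degree zero on $\PP^1(\Q)$ with coefficients in $\fo$. It carries an action of $\PGL_2(\Q)$.

\begin{lem}\label{pair}
The pair $(\G_N,\Delta)$ is finite, and $\mu(\G_N,\Delta)\le\psi(N)/6+2^{\nu(N)+2}$.
\end{lem}

\begin{proof}
The matrices $\left(\begin{smallmatrix}p^r&b\\0&1\end{smallmatrix}\right)$ with $r\in\Z$ and $b\in\Z[1/p]$ represent all cosets in $G/K$. Hence $G=\G_NK$. An element of $\G_N\cap K$ can be scaled by a power of $p$ into $\GL_2(\Z_p)$, and it then lies in $\G_0(N)$. So $\G_N\cap K$ is the image of $\G_0(N)$, and the claim follows from Lemma \ref{appendix} in the Appendix.
\end{proof}

For $f\in\New_k(pN)$, let $\phi_f^\pm\in\Hom_{\G_0(pN)}(\Delta,V^*)$ be the two classical modular symbols of $f$, where $V^*$ is the dual of $V$. We divide them by complex periods so that they are algebraic, and take $E$ large enough to contain their values. Define
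\[
\Res:\cO\longrightarrow V^*,\qquad \Res(F)(P)=\text{the residue of $P(z)F(z)\,dz$ on $p^{-1}<|z|<1$}.
\]
This map is equivariant for the Iwahori subgroup of matrices in $K$ which are upper triangular modulo $p$. We use the description of $\cL(f)$ which was given by Darmon \cite{Da} in weight $2$ and by Orton \cite{Or} in higher weight.

\begin{thm}[Orton; see also \cite{Br10,BDI}]\label{orton}
Let $f\in\New_k(pN)$. There are $i_f\in\{0,1\}$ and $\Phi_f^\pm\in\Hom_{\G_N}(\Delta\otimes\eta^{i_f},\cO)$ such that
\[
\Res\circ\Phi_f^\pm=\phi_f^\pm,\qquad \delta_0\Phi_f^\pm=\cL(f)\,\delta_\ord\Phi_f^\pm .
\]
\end{thm}

Here $i_f$ records the sign of $a_p(f)$. The map $\Phi_f^\pm$ is the Poisson transform \cite{Te} of the distribution-valued modular symbol of $f$, and the two classes in the second equality are Orton's $lc_f$ and $oc_f$. That equality is usually stated for the subgroup $\G_N\cap\ker\eta$. This subgroup has index $2$, so restriction to it is injective on $H^1$.

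\begin{proof}[Proof of Theorem \ref{main}]
Consider the pairs $(f,d)$ with
\[
f\in\New_k(pN'),\qquad dN'\mid N,\qquad \cL(f)=\lambda .
\]
Their number is $m_k(N,\lambda)$. We take $E$ large enough for all of them. By Theorem \ref{orton} and Lemma \ref{lift}, $\Phi_f^\pm$ has a lift
\[
\widetilde\Phi_f^\pm\in\Hom_{\G_{N'}}(\Delta\otimes\eta^{i_f},\cO_{-\lambda}).
\]
Put $\alpha_d=\left(\begin{smallmatrix}d&0\\0&1\end{smallmatrix}\right)$. Since $\alpha_d\G_N\alpha_d^{-1}\subset\G_{N'}$, the map
\[
\widetilde\Phi_{f,d}^\pm(m)=\alpha_d^{-1}\,\widetilde\Phi_f^\pm(\alpha_dm)\qquad(m\in\Delta)
\]
belongs to $\Hom_{\G_N}(\Delta\otimes\eta^{i_f},\cO_{-\lambda})$.

We compose $\widetilde\Phi_{f,d}^\pm$ with the $(k-1)$-st derivative and then with $\Res$. As $p\nmid d$, the element $\alpha_d$ lies in the Iwahori subgroup. So the result is $m\mapsto\alpha_d^{-1}\phi_f^\pm(\alpha_dm)$, which is a non-zero multiple of the modular symbol of sign $\pm$ of $f(dz)$. The forms $f(dz)$ are linearly independent by Atkin--Lehner theory. By the Eichler--Shimura isomorphism, their $2m_k(N,\lambda)$ symbols are linearly independent over $\overline{\Q}$, and hence over $E$. It follows that the maps $\widetilde\Phi_{f,d}^\pm$ are linearly independent.

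Now Theorem \ref{key} and Lemma \ref{pair} give
\[
2m_k(N,\lambda)\le\kappa_p\,\mu(\G_N,\Delta)\le\kappa_p\Big(\frac{\psi(N)}6+2^{\nu(N)+2}\Big).\qedhere
\]
\end{proof}

\section{Density and exceptional zeros; proofs of Theorem \ref{density} and Corollary \ref{zero}}

Let $e_\infty(N)$ be the number of cusps of $\G_0(N)$, and $e_j(N)$ $(j=2,3)$ the number of its elliptic points of order $j$. Recall that
\[
\dim S_k(\G_0(N))=\frac{k-1}{12}\psi(N)-\frac12e_\infty(N)+c_2(k)e_2(N)+c_3(k)e_3(N),
\]
where $|c_2(k)|\le\frac14$ and $|c_3(k)|\le\frac13$ (cf. \cite{Ma}). Since $p\nmid N$, we have $\psi(pN)=(p+1)\psi(N)$ and $e_\infty(pN)=2e_\infty(N)$. For $j=2,3$, we have $0\le e_j(pN)\le2e_j(N)\le2^{\nu(N)+1}$. The contributions of the cusps cancel in
\[
D_k(N)=\dim S_k(\G_0(pN))-2\dim S_k(\G_0(N)),
\]
and we obtain
\begin{equation}\label{dim}
\Big|D_k(N)-\frac{(k-1)(p-1)}{12}\psi(N)\Big|\le2^{\nu(N)+1}.
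\end{equation}

\begin{proof}[Proof of Theorem \ref{density}]
For fixed $p$ and $N$, we have $|\New_k(pN)|=ck+O(1)$ with $c>0$ by \cite{Ma}. So (1) follows from Theorem \ref{main} with $\lambda=0$. Since $2^{\nu(N)}=o(\psi(N))$, (2) follows from Theorem \ref{main} and \eqref{dim}.

For (3), we may assume $k\ge50$, because $m_k(N,\lambda)\le D_k(N)$. We have $\kappa_p\le12(p-1)$ and $2^{\nu(N)}\le\psi(N)$. Hence
\[
m_k(N,\lambda)\le25(p-1)\psi(N),\qquad D_k(N)\ge\frac{k-25}{12}(p-1)\psi(N)\ge\frac k{24}(p-1)\psi(N),
\]
which gives the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{zero}]
When $a_p(f)=\chi(p)p^{k/2-1}$, the exceptional zero formula \cite{St,Or,Em05} states that
\[
L_p(f,\chi,k/2)=0,\qquad L_p'(f,\chi,k/2)=\cL(f)\,L^{\rm alg}(f,\chi,k/2).
\]
Here $L^{\rm alg}(f,\chi,k/2)$ is the algebraic number obtained by dividing $L(f,\chi,k/2)$ by a non-zero period. So the zero is simple whenever $\cL(f)\ne0$, and we apply Theorem \ref{main} with $\lambda=0$.
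\end{proof}

\section{Mumford curves and Hilbert modular forms; proof of Theorem \ref{mumford}}

Let $\G$ and $W$ be as in Theorem \ref{mumford}, with $W$ defined over $E$. Let $M$ be the $\fo$-dual of a stable lattice in $W$. Then
\[
S_k(\G,W)=(\cO\otimes_EW)^\G=\Hom_\G(M,\cO).
\]

\begin{proof}[Proof of Theorem \ref{mumford}]
Put $h=|\G\bs G/K|$. The module $M$ is generated over $\fo$ by $\dim W$ elements, so $(\G,M)$ is a finite pair with $\mu(\G,M)\le h\dim W$. By Lemma \ref{lift}, $S_k(\G,W)_\lambda$ is a quotient of $\Hom_\G(M,\cO_{-\lambda})$. The first claim now follows from Theorem \ref{key}.

Suppose that $\G$ is torsion free. It acts freely and without inversions on the Bruhat--Tits tree, and the quotient graph has $h$ vertices and $h(p+1)/2$ edges. So the genus $g$ of the Mumford curve $X=\G\bs\Omega$ satisfies $g-1=h(p-1)/2$. The representation $W$ defines a vector bundle on $X$ with a connection, and such a bundle has degree zero. The space $S_k(\G,W)$ consists of the sections of its twist by the $(k/2)$-th power of the canonical bundle. By the Riemann--Roch theorem,
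\[
\dim S_k(\G,W)\ge(k-1)(g-1)\dim W=\tfrac12(k-1)(p-1)\,h\dim W .
\]
Since $\kappa_p\le12(p-1)$, the second claim follows from the first.
\end{proof}

Let $F$ be a totally real field, and $\fp$ a prime of $F$ with $F_\fp=\Q_p$. Let $\iota_0:F\to\overline{\Q}_p$ be the unique embedding which induces $\fp$. Let $D$ be a totally definite quaternion algebra over $F$ which is split at $\fp$, and let $\mathcal G$ be the algebraic group $D^\times/F^\times$. Fix a compact open subgroup $U^\fp$ of $\mathcal G(\mathbb A_{F,f}^\fp)$. Consider the Hilbert newforms of even weight $(k_\iota)_{\iota:F\to\overline{\Q}_p}$ with the following properties:
\begin{itemize}
\item the central character is trivial;
\item the component at $\fp$ is an unramified twist of the Steinberg representation;
\item the Jacquet--Langlands transfer to $\mathcal G$ exists and has a non-zero $U^\fp$-fixed vector.
\end{itemize}
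Chida, Mok and Park \cite{CMP} attach to such a form an $\cL$-invariant at $\fp$. It is the $\cL$-invariant, in the sense of Section \ref{pre}, of the associated rigid analytic form.

\begin{cor}\label{hilbert}
Suppose $k_{\iota_0}\ge4$. The number of these newforms whose $\cL$-invariant at $\fp$ is a given $\lambda$ is
\[
O\Big(\frac1{k_{\iota_0}}\prod_\iota k_\iota\Big),
\]
where the implied constant depends only on $F$, $\fp$, $D$ and $U^\fp$.
\end{cor}

\begin{proof}
Let $x_1,\dots,x_t$ represent $\mathcal G(F)\bs\mathcal G(\mathbb A_{F,f}^\fp)/U^\fp$, and put $\G^{(j)}=\mathcal G(F)\cap x_jU^\fp x_j^{-1}$. These are discrete cocompact subgroups of $\mathcal G(F_\fp)=G$. Let $W$ be the tensor product, over $\iota\ne\iota_0$, of the algebraic representations of dimension $k_\iota-1$. Each $\iota\ne\iota_0$ induces a prime different from $\fp$, and at that prime $\G^{(j)}$ lies in a compact subgroup. Hence $W$ has a $\G^{(j)}$-stable lattice. The rigid analytic forms attached to distinct newforms have distinct systems of Hecke eigenvalues, so they are linearly independent in
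\[
\bigoplus_{j=1}^t\big(S_{k_{\iota_0}}(\G^{(j)},W)\oplus S_{k_{\iota_0}}(\G^{(j)},W\otimes\eta)\big).
\]
We apply Theorem \ref{mumford} to each summand.
\end{proof}

The trivial bound given by the dimension is $O(\prod_\iota k_\iota)$, so we again save a full power of the weight at $\fp$. The assumption $F_\fp=\Q_p$ is needed for Theorems \ref{banach} and \ref{reduction}.

\section{Appendix}

Here we supply the bound for the number of generators of $\Delta$ which was used in Lemma \ref{pair}. The argument is the usual one with Farey polygons, going back to Manin \cite{Man}.

\begin{lem}\label{appendix}
As an $\fo[\G_0(N)]$-module, $\Delta$ is generated by at most $\psi(N)/6+2^{\nu(N)+2}$ elements.
\end{lem}

\begin{proof}
Let $\overline\G$ be the image of $\G_0(N)$ in $\PSL_2(\Z)$, and write $e_j=e_j(N)$. The group $\PSL_2(\Z)$ acts simply transitively on the oriented edges of the Farey tessellation. Under $\overline\G$, there are $e_2$ orbits of unoriented edges with non-trivial stabilizer, and $e_3$ orbits of triangles with non-trivial stabilizer. The total number of orbits of triangles is
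\[
t=\frac{\psi(N)+2e_3}{3}.
\]
The dual graph of the tessellation is a tree. We can therefore choose one triangle from each orbit so that their union is an ideal polygon $P$, and $P$ has $t+2$ sides.

By continued fractions, $\Delta$ is spanned by the divisors $[x]-[y]$, where $x,y$ are the ends of a Farey edge. Every Farey edge is $\overline\G$-equivalent to one which joins two vertices of $P$, and the divisor of the latter is a sum of divisors of sides of $P$. Hence it suffices to bound the number of $\overline\G$-equivalence classes of unoriented sides of $P$.

Let $a$ be a side, lying between a triangle $T\subset P$ and a triangle $T^*\not\subset P$. Choose $\gamma\in\overline\G$ with $\gamma T^*\subset P$; then $\gamma\ne1$. If $\gamma T\subset P$, then $\gamma T=T$, so $T$ is one of the $e_3$ triangles of $P$ with non-trivial stabilizer. Otherwise $\gamma a$ is a side of $P$, and it differs from $a$ unless $a$ has non-trivial stabilizer. It follows that at most $3e_3+e_2$ classes consist of a single side. The number of classes is thus at most
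\[
\frac{t+2+3e_3+e_2}{2}=\frac{\psi(N)}6+1+\frac{e_2}2+\frac{11e_3}6 .
\]
Since $e_2,e_3\le2^{\nu(N)}$, this proves the lemma.
\end{proof}

\end{document}
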